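\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem*{que}{Question}
\newtheorem*{thmintr}{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\CSpin}{CSpin}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal O}
\newcommand{\E}{\mathcal E}
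\newcommand{\M}{\mathcal M}
\newcommand{\Av}{\mathcal A}

\begin{document}
\title{Kuga--Satake Varieties from Hecke Eigensheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a K3 surface obtained from a semistable rational elliptic surface by a quadratic base change. We construct the Kuga--Satake variety of $X$ from the equation of $X$. It is isogenous to a power of the intermediate Jacobian of a summand in the cohomology of an explicit hypersurface. Up to isogeny this applies to all K3 surfaces of Picard number at least $13$ and to all K3 covers of Enriques surfaces. The proof shows that Drinfeld's Hecke eigensheaf of a rational elliptic surface comes from an abelian scheme, and identifies its fibres at Heegner points by Waldspurger's formula.
\end{abstract}

\maketitle
\section*{Introduction}

Rizov \cite{Ri} proves the main theorem of complex multiplication for K3 surfaces by starting from those of Picard number $20$. For these the construction of Shioda and Inose supplies an abelian surface which controls the Galois action. All other surfaces are reached through the period morphism. An abelian variety which controls the Galois action exists for every projective K3 surface $X$, namely the Kuga--Satake variety $\KS(X)$, see \cite{De1}. Its definition, however, is transcendental, and it is an old problem to find it in the algebraic geometry of $X$.

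This has been done for Kummer surfaces \cite{Mo}, for double planes branched along six lines \cite{Par}, for K3 surfaces related to varieties of Kummer type \cite{OG}, \cite{Fl}, \cite{FF}, and for certain surfaces with non-symplectic automorphisms, see \cite{vG}. In these cases either the transcendental lattice has small rank or the Hodge endomorphism field is a CM-field. A proof that the Kuga--Satake correspondence is always algebraic was announced by OpenAI in October 2026 and withdrawn because of a sign error, see \cite{LS}.

Here we solve the problem for a ten-dimensional family whose very general member has Hodge group $\SO(2,10)$. Let $f\colon W\to\P^1$ be the Weierstrass model of a semistable elliptic surface, with singular fibres over $t_1,\dots,t_n\neq0,\infty$. Put $\Delta=\prod(t-t_j)$ and $k=n-3$. A linear form $\eta\ne0$ on the polynomials of degree at most $k$ defines a hypersurface
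\[
 Z_\eta=\Bigl\{(x_1,\dots,x_k)\in W^k\ \Big|\ \eta\Bigl(\prod_i(t-f(x_i))\Bigr)=0\Bigr\}.
\]
Let $M_\eta$ be the summand of $H^{2k-1}(Z_\eta)(k-1)$ on which the inversion of each factor and each transposition of two factors act by $-1$. Let $X$ be the elliptic surface obtained by the base change $t=s^2$. Choose square roots $s_j$ of the $t_j$ and consider the linear form
\begin{equation}\label{xi}
 \xi(u)=\sum_{j=1}^n\frac{s_j\,u(t_j)}{\Delta'(t_j)}.
\end{equation}

\begin{thmintr}
Suppose that $W$ is rational, so that $X$ is a K3 surface, and that $n\geq5$. Let $W$ and the $s_j$ be defined over a finitely generated field $F\subset\C$, and fix a prime $\ell$. After a finite extension of $F$ there is an abelian scheme $\Av$ of relative dimension $2^{n-4}$, over an explicit open neighbourhood $U$ of $\xi$ in the projective space of linear forms, with the following properties.
\begin{enumerate}
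\item[(i)] For $\eta\in U(\C)$ there is an isomorphism of Hodge structures $H^1(\Av_\eta,\Q)\cong M_\eta$. If $\eta$ is algebraic over $F$, it is Galois equivariant on $\ell$-adic cohomology.
\item[(ii)] The Kuga--Satake variety of $X$ is isogenous to $\Av_\xi^{\,2^{23-n}}$.
\item[(iii)] On a suitable model of $U$ over $\Z$, the Frobenius traces of the fibres of $\Av$ are, up to the sign $(-1)^{k-1}$, values of the automorphic newforms attached to the reductions of $W$.
\end{enumerate}
\end{thmintr}

For a general $W$ one has $n=12$ and $\Av$ has dimension $256$. We deduce that the Kuga--Satake variety of any K3 surface of Picard number at least $13$, or with an Enriques involution, is obtained in this way (Corollary \ref{large}). This includes all K3 surfaces of CM-type whose field has degree at most $8$.

The construction does not require $W$ to be rational. In general $M_\xi$ and a companion with $k=n-2$ form a spin representation for $H^2(X)$, of Hodge level $p_g(X)$ (Theorem \ref{spin}). This gives explicit Kuga--Satake lifts, in the sense studied by Patrikis \cite{Pat}, for surfaces of arbitrarily large geometric genus.

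The proof has three parts. First we show that the hyperplane $\xi=0$ is transversal to the relevant sheaf, so that $M_\xi$ is a fibre of an irreducible variation of Hodge structure. Next we work over finite fields. There the trace of Frobenius on $M_\eta$ is a Fourier expansion of a newform, the form $\xi$ corresponds to a Heegner point, and Waldspurger's formula computes the square of the trace. Finally Chebotarev's theorem and $p$-adic Hodge theory give the Hodge numbers, and Faltings' theorem gives the isogeny.

Several of the ideas come from elsewhere. The local system formed by the $M_\eta$ is the one from which Drinfeld \cite{Dr} builds his Hecke eigensheaf; see also \cite{La}, \cite{He} and, for its Hodge theory with five marked points, \cite{DP}. Estimates like our Lemma \ref{ss} go back to Deligne and Laumon, and were used for squarefree level by Sawin \cite{Saw}. The principle that a toric period of an eigensheaf should be a spinor appears in the work of Lysenko \cite{Ly} and of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}. As far as we know, the abelian scheme $\Av$ and its relation to K3 surfaces are new.

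We do not prove that the Kuga--Satake correspondence of $X$ is induced by an algebraic cycle. We return to this in Section \ref{final}.

\medskip\noindent
{\bf Notations and Conventions}

\medskip\noindent
Cohomology of a variety is that of its geometric fibre. It has coefficients in $\Q$ or $\Q_\ell$, according to the context. We write $\Fr$ for the geometric Frobenius. The space of polynomials in $t$ of degree at most $k$ is denoted by $P_k$ and identified with $H^0(\P^1,\O(k))$. Thus $\P(P_k)$ is the space of effective divisors of degree $k$ on $\P^1$. The hyperplane defined by a linear form $\eta$ is $H_\eta$. The variety $\KS(X)$ is formed with the even Clifford algebra of the primitive cohomology for some polarization. It has dimension $2^{19}$, and its isogeny class depends only on the polarized rational transcendental Hodge structure of $X$, see \cite{Mo}.

\section{Elliptic Surfaces and Symmetric Powers}
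\subsection{Marked Elliptic Surfaces}
Let $F$ be a field of characteristic zero or a finite field of characteristic greater than $3$.

\begin{dfn}
A \emph{marked elliptic surface} over $F$ consists of:
\begin{enumerate}
\item[(a)] the minimal Weierstrass model $f\colon W\to\P^1$ of an elliptic curve $E$ over $F(t)$ which has non-constant $j$-invariant, is semistable everywhere, and has good reduction at $0$ and $\infty$;
\item[(b)] a polynomial $\prod_{j=1}^n(s-s_j)\in F[s]$ such that the numbers $t_j=s_j^2$ are distinct and are exactly the points of bad reduction.
\end{enumerate}
\end{dfn}

The linear form \eqref{xi} is then defined over $F$ on every $P_k$. Let $\pi\colon\P^1\to\P^1$ be the map $t=s^2$, and let $X$ be the minimal elliptic surface with generic fibre $E_{F(s)}$. If $\chi=\chi(\O_W)$, then $p:=p_g(X)=2\chi-1$.

Put $\E=R^1f_*\Q_\ell$, or $R^1f_*\Q$ over $\C$. It is the middle extension of a geometrically absolutely irreducible local system of rank two, with non-trivial unipotent monodromy at the $t_j$. Therefore its only cohomology group is $H^1(\P^1,\E)$, and this has dimension $n-4$ by the Euler characteristic formula. In the same way
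\[
 V:=H^1(\P^1,\pi^*\E)(1)
\]
has dimension $2n-4$. It is the orthogonal complement in $H^2(X)(1)$ of the zero section and the components of fibres. Over $\C$ it has $h^{1,-1}=p$. Since $H^1(\P^1,\E)$ has $h^{2,0}=\chi-1$, we have $n-4\geq2\chi-2$, and hence
\begin{equation}\label{h00}
 h^{0,0}(V)=2n-4-2p>0.
\end{equation}

\subsection{The Summands $M_\eta$}
From now on $k$ is $n-3$ or $n-2$. Let $\sigma\colon(\P^1)^k\to\P(P_k)$ be the addition map and put
\[
 \E^{(k)}=(\sigma_*\E^{\boxtimes k})^{\mathfrak S_k}.
\]
The stalk of this sheaf at $\sum m_xx$ is $\bigotimes\operatorname{Sym}^{m_x}\E_x$. As $\sigma$ is finite, $\E^{(k)}[k]$ is a pure, absolutely simple perverse sheaf. By the K\"unneth formula and because $k>n-4$,
\begin{equation}\label{acyclic}
 R\Gamma(\P(P_k),\E^{(k)})=\Bigl(\bigwedge\nolimits^kH^1(\P^1,\E)\Bigr)[-k]=0.
\end{equation}
For a non-zero linear form $\eta$ on $P_k$ we set
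\[
 M_\eta=H^{k-1}(H_\eta,\E^{(k)})(k-1).
\]
This agrees with the definition in the introduction. Indeed, $Z_\eta$ is the preimage of $H_\eta$ in $W^k$, and the part of $Rf_*\Q$ on which the inversion acts by $-1$ is $\E[-1]$. Because of the odd shift, the invariants of $\mathfrak S_k$ on $\E^{\boxtimes k}$ correspond to the sign character on the cohomology of $Z_\eta$.

\subsection{Transversal Hyperplanes}
In this section $F\subset\C$. For $J\subset\{1,\dots,n\}$ put $\Delta_J=\prod_{j\in J}(t-t_j)$.

\begin{dfn}
Let $U_k\subset\P(P_k^\vee)$ be the set of those $\eta$ which do not vanish identically on any of the subspaces
\begin{equation}\label{sub}
 \Delta_J\,w\,P_{k-|J|-m},\qquad 0\neq w\in P_m,\quad 2m+|J|\leq k.
\end{equation}
\end{dfn}
Since $w$ varies in a projective space, $U_k$ is open. It is defined over $F$.

\begin{lem}\label{xiU}
The form $\xi$ belongs to $U_k$ for both $k=n-3$ and $k=n-2$.
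\end{lem}
\begin{proof}
Suppose that $\xi$ vanishes on \eqref{sub}. Let $I$ be the complement of $J$. Then
\[
 \sum_{j\in I}\frac{s_jw(t_j)\,h(t_j)}{\Delta_I'(t_j)}=0\qquad\text{for all }h\in P_{k-|J|-m}.
\]
On the functions on $\{t_j\}_{j\in I}$ consider the perfect pairing with weights $1/\Delta_I'(t_j)$. By the residue theorem and a dimension count, the annihilator of $P_e$ is $P_{|I|-2-e}$. So there is $r\in P_{m+n-k-2}$ with $s_jw(t_j)=r(t_j)$ for $j\in I$. For both values of $k$ the polynomial
\[
 s\,w(s^2)-r(s^2)
\]
has degree at most $2m+n-k-1$. It has $|I|\geq2m+n-k$ distinct roots $s_j$, so it is zero. Its odd part gives $w=0$, a contradiction.
\end{proof}

\begin{lem}\label{ss}
For $\eta\in U_k(\C)$ the hyperplane $H_\eta$ is non-characteristic for $\E^{(k)}$.
\end{lem}
\begin{proof}
Let $A=\sum m_xx$ be the divisor of $u\in P_k$. A neighbourhood of $A$ is a product of symmetric powers of discs, and on it $\E^{(k)}$ is an external product. Consider one factor. It consists of monic polynomials of degree $\mu=m_x$ in a local coordinate $z$, and its tangent space at $z^\mu$ has the basis $1,z,\dots,z^{\mu-1}$.

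On the disc $\E$ is an extension of a sheaf $\mathcal B$ by the constant sheaf $\Q$. If $x$ is a point of good reduction, then $\mathcal B=\Q$. Otherwise $\mathcal B$ is the extension by zero of $\Q$ from the punctured disc. Hence $\E^{(\mu)}$ has a filtration whose graded pieces are the direct images of $\Q\boxtimes\mathcal B^{(b)}$ under the finite maps $(v,v')\mapsto vv'$, where $v$ and $v'$ are monic of degrees $a$ and $b$, and $a+b=\mu$. The sheaf $\mathcal B^{(b)}$ is either constant or the extension by zero of a constant sheaf from $\{v'(0)\neq0\}$.

The only point over $z^\mu$ is $(z^a,z^b)$, and there the differential is $(\dot v,\dot v')\mapsto z^b\dot v+z^a\dot v'$. We apply the estimate for the singular support of a proper direct image (Proposition 5.4.4 in \cite{KSch}). It shows that a covector in the singular support at $z^\mu$ kills $z^i$ for $i\geq\min(a,b)$ at a good point, and for $i\geq\min(a+1,b)$ at a bad point. In particular it kills $z^i$ for $i\geq\lfloor\mu/2\rfloor$, respectively for $i\geq\lceil\mu/2\rceil$.

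So every covector in the singular support at $A$, viewed as a linear form on $P_k/\C u$, kills the sections which vanish along
\[
 \sum_{x\text{ good}}\lfloor m_x/2\rfloor\,x+\sum_{x\text{ bad}}\lceil m_x/2\rceil\,x .
\]
These sections form a subspace \eqref{sub}, where $J$ indexes the bad points in the support of $A$. The conormal line of $H_\eta$ is spanned by $\eta$, which does not kill this subspace.
\end{proof}

\begin{prp}\label{vhs}
For $\eta\in U_k(\C)$ the group $H^i(H_\eta,\E^{(k)})$ vanishes unless $i=k-1$. The $M_\eta$ are the fibres of a polarizable variation of Hodge structure $\M_k$ of weight one on $U_k(\C)$, which is either zero or absolutely irreducible as a local system. Its $\ell$-adic counterpart is lisse on $U_k$ and has a perfect pairing with values in $\Q_\ell(-1)$.
\end{prp}
\begin{proof}
Let $p_1,p_2$ be the projections from the universal hyperplane to $\P(P_k)$ and $\P(P_k^\vee)$. Consider the Radon transform
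\[
 \mathcal R=Rp_{2*}p_1^*\E^{(k)}[2k-1].
\]
It is pure and self-dual up to a Tate twist. By the decomposition theorem it is a sum of shifted simple perverse sheaves. Since $p_1$ is a projective bundle, \eqref{acyclic} shows that $\mathcal R$ has no global cohomology. Hence none of the summands is constant. The Radon transform is a $t$-exact equivalence modulo constant sheaves \cite{Br}. It follows that $\mathcal R$ is perverse and absolutely simple.

By Lemma \ref{ss} and Propositions 5.4.4 and 5.4.5 in \cite{KSch}, the cohomology sheaves of $\mathcal R$ are locally constant on $U_k$. So there $\mathcal R$ is a single local system placed in degree $-k$. It underlies a polarizable variation of Hodge structure of weight $2k-1$ by \cite{Sa}. The pairing comes from Verdier duality.
\end{proof}

\section{A Square Root of the Central Value}
In this section the marked elliptic surface is defined over $\F_q$. Put $K=\F_q(t)$ and $K'=\F_q(s)$. For an effective divisor $A$ of degree $d$ on $\P^1$, let $a(A)$ be the trace of $\Fr$ on the stalk of $\E^{(d)}$ at $A$. These integers are the Dirichlet coefficients of the $L$-function of $E$. For a non-zero linear form $\eta$ on $P_k$ put
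\[
 S_k(\eta)=q^{1-k}\sum_{A\in H_\eta(\F_q)}a(A).
\]
We shall prove the following identity.

\begin{prp}\label{square}
For either choice of sign,
\[
 \bigl(S_{n-3}(\xi)\pm S_{n-2}(\xi)\bigr)^2=q\,\det(1\mp\Fr\mid V).
\]
\end{prp}

\subsection{The Newform}
The curve $E$ corresponds to a cuspidal representation $\Pi$ of $\PGL_2(\A_K)$ with conductor $D=\sum t_j$, see \cite{De2}. Its newform $\varphi$ is a function on pairs $\mathcal V'\subset\mathcal V$ of rank two bundles on $\P^1$ with $\mathcal V/\mathcal V'\cong\O_D$. It is invariant under twisting by line bundles. We normalize it so that its first Whittaker coefficient is $1$.

Let $0\to\O\to\mathcal V\to\mathcal L\to0$ be an extension with class $\eta\in H^0(\mathcal L\otimes\Omega^1)^\vee$, where $\deg(\mathcal L\otimes\Omega^1)=k$. Let $\mathcal V'$ be the preimage of $\mathcal L(-D)$. For a non-trivial character $\psi$ of $\F_q$, the Fourier expansion of $\varphi$ reads
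\[
 \varphi(\mathcal V'\subset\mathcal V)=q^{-k}\sum_{0\neq\omega\in H^0(\mathcal L\otimes\Omega^1)}a(\operatorname{div}\omega)\,\psi(\eta(\omega)),
\]
see \cite{Dr}, \cite{He}. The sum of $\psi(\eta(c\omega))$ over $c\in\F_q^\times$ is $q-1$ if $\eta(\omega)=0$, and $-1$ otherwise. The sum of $a(A)$ over all divisors of degree $k$ is zero by \eqref{acyclic}. For $\eta\neq0$ we obtain
\begin{equation}\label{fourier}
 \varphi(\mathcal V'\subset\mathcal V)=S_k(\eta).
\end{equation}

\subsection{Heegner Points}
Let $D_+=\sum s_j$, a divisor on the $s$-line. A line bundle $\mathcal N$ on the $s$-line gives a pair
\[
 \pi_*\mathcal N(-D_+)\subset\pi_*\mathcal N.
\]
Up to twisting it depends only on the parity of $\deg\mathcal N$. We call these two pairs the \emph{Heegner points}.

\begin{lem}\label{heegner}
The values of $\varphi$ at the two Heegner points are $S_{n-3}(\xi)$ and $S_{n-2}(\xi)$.
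\end{lem}
\begin{proof}
Take $\mathcal N=\O(D_+)$ or $\mathcal N=\O(D_++\infty)$, regarded as a sheaf of rational functions. The map $g\mapsto(g(s)-g(-s))/2s$ gives an exact sequence
\[
 0\to\O\to\pi_*\mathcal N\to\mathcal L\to0,
\]
with $\mathcal L=\O(D-\infty)$ in the first case and $\mathcal L=\O(D)$ in the second. The preimage of $\mathcal L(-D)$ is $\pi_*\mathcal N(-D_+)$. The sections of $\mathcal L\otimes\Omega^1$ are the forms $\omega=u\,dt/\Delta$ with $u\in P_{n-3}$, respectively $u\in P_{n-2}$.

Away from $D$ the sequence is split by $h\mapsto sh$. Near $t_j$ it is split, over $\bar\F_q$, by $h\mapsto(s+s_j)h$, since the factor $s+s_j$ cancels the pole at $-s_j$. The two splittings differ by multiplication by $s_j$. By Serre duality the extension class is therefore, up to sign,
\[
 \omega\mapsto\sum_js_j\Res_{t_j}\omega=\xi(u).
\]
Now apply \eqref{fourier}.
\end{proof}

\subsection{The Formula of Waldspurger}
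Let $T\subset\PGL_2$ be the torus with $T(K)=K'^\times/K^\times$, and let $N$ be the upper triangular unipotent group. Let $\varepsilon$ be the character of $K'/K$, and let $\psi_K$ be a non-trivial character of $\A_K/K$. All adelic groups have their Tamagawa measures. For a factorizable vector $\phi\in\Pi$ denote by $\mathcal P(\phi)$ its integral over $T(K)\backslash T(\A_K)$, and by $\mathcal W(\phi)$ its Whittaker coefficient. We use the two formulas
\begin{align}
 \frac{|\mathcal P(\phi)|^2}{\langle\phi,\phi\rangle}&=\frac{\zeta_K(2)\,L(\frac12,\Pi_{K'})}{2\,L(1,\Pi,\Ad)\,L(1,\varepsilon)}\;C_T\prod_v\alpha_v,\label{wald}\\
 \frac{|\mathcal W(\phi)|^2}{\langle\phi,\phi\rangle}&=\frac{\zeta_K(2)}{2\,L(1,\Pi,\Ad)}\;C_N\prod_v\beta_v.\label{rs}
\end{align}
The first is Waldspurger's formula \cite{Wa}, proved for function fields in \cite{CW}; see also \cite{YZ}. The second is the Rankin--Selberg formula for the Petersson norm, written as in \cite{LM}.

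Here $\alpha_v$ is the integral of the normalized matrix coefficient of $\phi_v$ over $T(K_v)$, and $\beta_v$ is its stable integral against $\psi_{K,v}^{-1}$ over $N(K_v)$. Each is divided by the local factor of the quotient of $L$-values which precedes it. The local measures give volume one to $\O_{K'_v}^\times/\O_v^\times$ and to the largest fractional ideal on which $\psi_{K,v}$ is trivial. The constants $C_T$ and $C_N$ are the Tamagawa volumes of the products of these compact groups.

\begin{proof}[Proof of Proposition \ref{square}]
In \eqref{wald} take the translate of $\varphi$ by an adelic representative of a Heegner point. It is invariant under the unit id\`eles of $K'$. The quotient $T(K)\backslash T(\A_K)$ has volume $2$. It consists of two free orbits of the image of the unit id\`eles, indexed by $\Pic(\P^1)/\pi^*\Pic(\P^1)$. So $C_T=1$, and by Lemma \ref{heegner}
\[
 \mathcal P=S_{n-3}(\xi)+S_{n-2}(\xi).
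\]
In \eqref{rs} take the diagonal translate of $\varphi$ which gives the first Whittaker coefficient. It has the same norm, and $\mathcal W=1$. Both curves are rational, so $L(1,\varepsilon)=1$ and $C_N=q^{-1}$.

We claim that $\alpha_v=\beta_v$ for all $v$. Suppose first that $v$ splits in $K'$; by the marking this includes all places in $D$. The local vector is then the newvector $W_v$ with respect to a split torus. Use the inner product of the Kirillov model, with $W_v(1)=1$. The toric integral is $L(\frac12,\Pi_v)^2/\langle W_v,W_v\rangle$ and the unipotent integral is $\zeta_v(1)/\langle W_v,W_v\rangle$. Thus
\[
 \alpha_v=\beta_v=\frac{\zeta_v(1)\,L(1,\Pi_v,\Ad)}{\zeta_v(2)\,\langle W_v,W_v\rangle}.
\]
If $v$ is inert, all data are unramified and $\alpha_v=\beta_v=1$. If $v$ is $0$ or $\infty$, then $\Pi_v$ is unramified, with Satake parameters $\gamma^{\pm1}$ say, and $\beta_v=1$. The group $T(K_v)$ consists of two cosets of the units, and the non-trivial one moves the vertex of the tree fixed by the units to a neighbour. So the toric integral equals
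\[
 1+\frac{q^{1/2}(\gamma+\gamma^{-1})}{q+1}
 =\frac{(1+\gamma q^{-1/2})(1+\gamma^{-1}q^{-1/2})}{1+q^{-1}}
 =\frac{\zeta_v(2)L(\frac12,\Pi_v)}{L(1,\Pi_v,\Ad)},
\]
and $\alpha_v=1$. This proves the claim.

Dividing \eqref{wald} by \eqref{rs} we find
\[
 \mathcal P^2=q\,L(\tfrac12,\Pi_{K'})=q\det(1-\Fr\mid V).
\]
For the other sign apply this to the quadratic twist of $E$ by $\F_{q^2}$. The twist multiplies $a(A)$ by $(-1)^{\deg A}$, and the action of $\Fr$ on $V$ by $-1$.
\end{proof}

\section{Kuga--Satake Varieties}
Now let the marked elliptic surface be defined over a finitely generated field $F\subset\C$, and put $\Gamma_F=\Gal(\bar F/F)$. Write $M^+$ for $M_\xi$ with $k=n-3$, and $M^-$ for $M_\xi$ with $k=n-2$. Let $\nu$ be the character of $\Gamma_F$ on $\Q_\ell(-1)$.

\subsection{The Spin Representation}
\begin{thm}\label{spin}
Let $W$ be any marked elliptic surface over $F$, and $p=p_g(X)$.
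\begin{enumerate}
\item[(a)] For all $g\in\Gamma_F$ one has
\[
 \bigl(\tr(g\mid M^+)\pm\tr(g\mid M^-)\bigr)^2=\nu(g)\det(1\pm g\mid V).
\]
\item[(b)] The Hodge structures $M^+$ and $M^-$ have dimension $2^{n-3}$, and their non-zero Hodge numbers are
\[
 h^{\frac{1+p}2-i,\,\frac{1-p}2+i}=2^{\,n-3-p}\binom pi,\qquad 0\leq i\leq p.
\]
\item[(c)] After a finite extension of $F$, the semisimplification of $V\otimes\bar\Q_\ell$ lifts to $\CSpin(V)(\bar\Q_\ell)$ in such a way that the spin representation is the semisimplification of $(M^+\oplus M^-)\otimes\bar\Q_\ell$.
\end{enumerate}
\end{thm}
\begin{proof}
(a) Choose a regular finitely generated ring $R$ with fraction field $F$, in which $6\ell$ is invertible. After localizing we may assume that $W$ and its marking extend over $R$, that all closed fibres are marked elliptic surfaces with $n$ singular fibres, and that the sheaves with stalks $V$ and $H^i(H_\xi,\E^{(k)})$ are lisse. By Lemma \ref{xiU} and Proposition \ref{vhs} the latter vanish for $i\neq k-1$. At a closed point the trace formula therefore gives
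\begin{equation}\label{trace}
 S_k(\xi)=(-1)^{k-1}\tr(\Fr\mid M_\xi).
\end{equation}
The two values of $k$ have opposite parity. So Proposition \ref{square} gives (a) for Frobenius elements. These are dense by Chebotarev's theorem.

(b) By (a) we have, in the Grothendieck ring of $\ell$-adic representations,
\[
 ([M^+]\pm[M^-])^2=\sum_i(\pm1)^i\Bigl[\Bigl(\bigwedge\nolimits^iV\Bigr)(-1)\Bigr].
\]
Embed $F$ in a finite extension of $\Q_\ell$ and restrict to its Galois group. The $M^\pm$ are cut out of the cohomology of proper varieties by finite groups of automorphisms. By the de Rham comparison theorem for arbitrary varieties \cite{Be}, they are Hodge--Tate with weights given by their Hodge numbers. The same holds for $V$. Put $h_\pm(z)=\sum h^{a,b}(M^\pm)z^{a-b}$. Then
\[
 (h_+\pm h_-)^2=(1\pm1)^{2n-4-2p}(1\pm z^2)^p(1\pm z^{-2})^p .
\]
By \eqref{h00} the lower sign gives $h_+=h_-$. The upper sign then gives $h_\pm=2^{n-3-p}(z+z^{-1})^p$.

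(c) Let $G$ be the Zariski closure of $\Gamma_F$ acting on the semisimplification of $M^+\oplus M^-\oplus V\oplus\Q_\ell(-1)$ over $\bar\Q_\ell$. After a finite extension it is connected. The semisimplification of an orthogonal representation is orthogonal, so $G$ maps to $\SO(V)\times\mathbb G_m$, the second component being $\nu$. Let $\tilde G\to G$ be the pull-back of the double cover $\CSpin(V)\to\SO(V)\times\mathbb G_m$.

The square of the spin character is $\nu(g)\det(1+g\mid V)$. By (a), the characters of the spin representation and of $M^+\oplus M^-$ have the same square on $\tilde G$. They have the same non-zero value at $1$, so they agree on the identity component $\tilde G^0$. At the non-trivial element of $\ker(\tilde G\to G)$ they have opposite values. Hence this element is not in $\tilde G^0$, and $\tilde G^0\to G$ is an isomorphism. Its inverse gives the lift.
\end{proof}

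Since $U_k$ is connected, the Hodge numbers in (b) are those of every fibre of $\M_k$.

\subsection{Proof of the Main Theorem}
Suppose that $W$ is rational and $n\geq5$. Put $k=n-3$, $U=U_k$ and $\M=\M_k$.

\medskip\noindent
{\bf Step 1:} We construct $\Av$. We have $p=1$. By Proposition \ref{vhs} and Theorem \ref{spin}(b), the variation $\M$ is polarizable, absolutely irreducible, of rank $2^{n-3}$ and of type $\{(1,0),(0,1)\}$. It contains a lattice, since it comes from geometry. By the theorems of Riemann and Borel it is the first cohomology of a polarized abelian scheme over $U_\C$.

This abelian scheme is a member of a family of abelian schemes over $U$, parametrized by a connected variety over $\bar F$. Let $\Av$ be a member over an $\bar F$-point. Its first cohomology $\mathcal H$ is isomorphic to $\M$ as a local system. By the theorem of the fixed part, $\operatorname{Hom}(\mathcal H,\M)$ is a rational Hodge structure of weight zero. It has dimension one, so it is of type $(0,0)$. Thus $\mathcal H\cong\M$ as variations of Hodge structure. We extend $F$ so that $\Av$ is defined over it.

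\medskip\noindent
{\bf Step 2:} We prove (i) and (iii). The group $\Gamma_F$ acts on the line $\operatorname{Hom}(\mathcal H,\M)\otimes\Q_\ell$ by a character $\kappa$, and $\M_\ell\cong\mathcal H_\ell\otimes\kappa$. Both $\M_\ell$ and $\mathcal H_\ell$ have perfect pairings with values in $\Q_\ell(-1)$. So $\M_\ell\cong\M_\ell\otimes\kappa^2$, and $\kappa^2=1$ by geometric irreducibility. After an extension of degree at most two $\kappa$ is trivial. This proves (i).

Spread out $U$, $\Av$ and the isomorphism $\M_\ell\cong\mathcal H_\ell$ over a finitely generated ring. Formula \eqref{trace} then holds for every closed point $\eta$ in place of $\xi$. Together with \eqref{fourier} it proves (iii).

\medskip\noindent
{\bf Step 3:} We prove (ii). Let $P$ be the primitive part of $H^2(X)(1)$. We use the following result of Deligne \cite{De1}, see also \cite{An}. After a finite extension, $\KS(X)$ is defined over $F$, and $\Gamma_F$ acts on $H:=H^1(\KS(X),\Q_\ell)=C^+(P)$ by left multiplication through a homomorphism to $\CSpin(P)$. This homomorphism has norm $\nu$ and lifts the action on $P$.

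Over $\bar\Q_\ell$ the space $C^+(P)$ is a sum of $2^{10}$ copies of the spin representation. In the odd dimension $21$, the square of the spin character is $\frac12\nu(g)\det(1+g\mid P)$. Extend $F$ so that $\Gamma_F$ acts trivially on $\Pic(X_{\bar F})$. Then $\det(1+g\mid P)=2^{25-2n}\det(1+g\mid V)$, and so
\[
 \tr(g\mid H)^2=2^{44-2n}\,\nu(g)\det(1+g\mid V).
\]
The space $V$ contains $H^1(\P^1,\E)(1)$, which has dimension $n-4>0$ and is spanned by divisor classes because $W$ is rational. Hence $\det(1-g\mid V)=0$. By Theorem \ref{spin}(a) the traces on $M^+$ and $M^-$ are equal, and
\[
 \tr(g\mid H)^2=\bigl(2^{23-n}\tr(g\mid M^+)\bigr)^2.
\]
After a further extension the Zariski closure of $\Gamma_F$ acting on $H\oplus M^+$ is connected, hence an irreducible variety. Both traces are positive at $g=1$, so
\[
 \tr(g\mid H)=2^{23-n}\tr(g\mid M^+).
\]
By (i) we have $M^+\cong H^1(\Av_\xi,\Q_\ell)$. The semisimplicity and isogeny theorems of Faltings over finitely generated fields \cite{Fa} now show that $\KS(X)$ is isogenous to $\Av_\xi^{\,2^{23-n}}$.\qed

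\subsection{K3 Surfaces of Large Picard Number}
We give $H^2$ the negative of the intersection form. Let $\Lambda$ be the rational quadratic space which is the sum of two hyperbolic planes and of $E_8\otimes\Q$.

\begin{cor}\label{large}
Let $S$ be a complex projective K3 surface whose rational transcendental lattice $T_{S,\Q}$ embeds isometrically in $\Lambda$. Then there is a marked rational elliptic surface with $n=12$ such that $T_{S,\Q}$ and $T_{X,\Q}$ are Hodge isometric, and $\KS(S)$ is isogenous to $\Av_\xi^{\,2^{11}}$. The hypothesis holds if $S$ has Picard number at least $13$, and if $S$ covers an Enriques surface.
\end{cor}
\begin{proof}
Let $n=12$ and write $V=V^+\oplus V^-$ according to the involution $s\mapsto-s$. Then $V^+\cong E_8(2)\otimes\Q\cong E_8\otimes\Q$, and the complement of $V$ in $H^2(X)$ is a hyperbolic plane. By Witt's theorem $V^-\cong\Lambda$.

The Weierstrass coefficients of $W$ are binary forms of degrees $4$ and $6$, so they vary in a space of dimension $12$. A K3 surface has only countably many elliptic fibrations with a section, and a non-constant $j$-map is preserved by only finitely many involutions of the base. So $X$ determines the coefficients up to countably many choices and up to the two scalings, of the equation and of $t$. By the Torelli theorem the local period map of $V^-$ has fibres of dimension at most $2$. Its target has dimension $10$, so its image contains an open set.

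An embedding of $T_{S,\Q}$ in $\Lambda$ gives a point of the same period domain. The group $\SO(\Lambda)(\Q)$ is dense in $\SO(\Lambda)(\R)$, which acts transitively. Therefore we can move this point into the open set. This gives $X$, and the main theorem gives the isogeny.

If $S$ has Picard number at least $13$, then $\dim\Lambda-\dim T_{S,\Q}\geq3$ and there is an embedding over $\R$. So there is one over $\Q$ by the Hasse--Minkowski theorem. If $S$ covers an Enriques surface, then $T_{S,\Q}$ lies in the anti-invariant part of $H^2(S,\Q)$, which is isometric to $\Lambda$.
\end{proof}

The Hodge isometry in the corollary is induced by an algebraic cycle on $S\times X$, by the theorem of Buskin \cite{Bu}.

\subsection{Final Comments}\label{final}
{\bf (A) Complex multiplication.} Suppose that $S$ is of CM-type, that is, its Mumford--Tate group is a torus. If its Hodge endomorphism field has degree at most $8$, then its Picard number is at least $14$ and Corollary \ref{large} applies. The abelian variety $\Av_\xi$ is then of CM-type, because $\KS(S)$ is. It takes the place which the product of two elliptic curves has in \cite{Ri}. The theorem of Shimura and Taniyama describes the Galois action on $M_\xi$, and Theorem \ref{spin}(a) relates it to the action on $H^2(X)$. In particular the sums $S_9(\xi)$ are sums of values of Hecke characters, over a suitable number field.

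\medskip\noindent
{\bf (B) Algebraic cycles.} The Hodge structure $M_\eta$ has level one when $W$ is rational. The generalized Hodge conjecture therefore predicts a positive answer to the following question.

\begin{que}
Is the isomorphism $H^1(\Av_\eta)\cong M_\eta$ induced by a family of algebraic cycles of dimension $k-1$ on $Z_\eta$?
\end{que}

We do not know this for $n=12$. A positive answer would link $\KS(X)$ by an algebraic correspondence to a variety built from $W$. It seems a natural first step towards the algebraicity of the Kuga--Satake correspondence for these surfaces.

\end{document}
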